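\documentclass[11pt,oneside,reqno]{amsproc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{mainthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Circle}{\mathbb S^1}
\newcommand{\E}{\mathcal E}
\newcommand{\Lyap}{\mathscr L}
\newcommand{\dd}{\mathfrak d}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rem}{rem}
\DeclareMathOperator{\inter}{int}
\newcommand{\id}{\mathrm{id}}
\numberwithin{equation}{section}

\title[The regularity threshold for unmarked spectral rigidity]{The regularity threshold for unmarked spectral rigidity of expanding circle maps}
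\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The length spectrum of an expanding circle map is the set of logarithms of its periodic multipliers. Drach and Kaloshin proved that it determines a prevalent $C^k$ map locally, provided $k$ is large in terms of the degree and the expansion bounds. Their argument uses only that the spectrum of a nearby map is contained in that of the given one. We show that the critical regularity for this property is $2$. For every real $r>2$, a prevalent $C^r$ map is locally determined, with a Lipschitz stability estimate, and the prevalent set is closed under all $C^\infty$ perturbations. For every $r\in(1,2)$, a prevalent $C^r$ map is approximated by Cantor families of mutually isospectral maps whose common spectrum is contained in its own. In particular, local spectral rigidity fails on a dense set below $C^2$.
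\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A closed negatively curved surface can be recovered from the lengths of its closed geodesics if each length is labelled by its free homotopy class \cite{Croke,Otal}. Without the labels this is false \cite{Vigneras,Sunada}, and one looks for local statements instead. Drach and Kaloshin \cite{DK} obtained such a statement for expanding circle maps that are typical and have many derivatives. The subject of this paper is how many derivatives are needed, and what happens when there are fewer.

\subsection{Setup and main results}

Fix $d\ge2$ and a real number $r>1$. Let $\E_d^r$ be the set of $C^r$ maps $f$ of $\Circle=\mathbb R/\mathbb Z$ of degree $d$ with $f(0)=0$ and $f'>1$. For noninteger $r$, $C^r$ is the H\"older class. The set $\E_d^r$ is open in the affine space $E_d+X^r$, where $E_d(x)=dx$ and $X^r=\{v\in C^r(\Circle,\mathbb R):v(0)=0\}$. The \emph{length} of a point $x=f^n(x)$ is $\lambda_n^f(x)=\log(f^n)'(x)$. The \emph{length spectrum} $\Lyap(f)$ is the set of all lengths; it records neither periods nor multiplicities.

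Two maps $f,g\in\E_d^r$ are related by a unique orientation-preserving homeomorphism $\phi$ with $\phi\circ g=f\circ\phi$ and $\phi(0)=0$, the \emph{marking conjugacy}. We compare their marked and unmarked spectra by
\begin{align*}
 \dd(f,g)&:=\sup_{n\ge1}\ \max_{g^n(x)=x}\frac{|\lambda_n^f(\phi(x))-\lambda_n^g(x)|}{n},\\
 \eta_L(f,g)&:=\max\{\dist(\ell,\Lyap(g)):\ell\in\Lyap(f),\ \ell\le L\},
\end{align*}
where an empty maximum is zero. We say that $g\in\E_d^r$ is
\begin{itemize}
\item \emph{locally rigid} if $\phi$ is a $C^r$ diffeomorphism for every $f$ sufficiently $C^r$-close to $g$ with $\Lyap(f)=\Lyap(g)$;
\item \emph{strongly locally rigid} if the same holds under the weaker assumption $\Lyap(f)\subset\Lyap(g)$;
\item \emph{spectrally stable} if for all $R>0$ and $\kappa<r-1$ there are $\eps,C>0$ such that every $f\in\E_d^r$ with $\|f\|_{C^r}\le R$ and $\|f-g\|_{C^1}\le\eps$ satisfies
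\begin{equation}\label{eq:stable}
 \dd(f,g)\le C\bigl(\eta_L(f,g)+e^{-\kappa L}\bigr)\qquad\text{for all }L>0.
\end{equation}
\end{itemize}
Each property implies the previous one, because $\dd(f,g)=0$ makes $\phi$ a $C^r$ diffeomorphism (\cite{SS}; see also Lemma~\ref{lem:interp}).

Following \cite{HSY}, a subset of $\E_d^r$ is \emph{prevalent} if its complement lies in a Borel set $\mathcal N$ with the following property: some compactly supported probability measure $\mu$ on $X^r$ satisfies $\mu\{v:g_*+v\in\mathcal N\}=0$ for all $g_*\in E_d+X^r$. Prevalent sets are dense.

The main result of \cite{DK} (Theorem~2 there) says that local rigidity is prevalent among the maps with $\Lambda<g'<\Omega$ when $r$ is an integer and $r\ge k_0(d,\Lambda,\Omega)$. The value worked out in that paper, for $d=2$ and $1.9<g'<2.1$, is $10000$. The spectra enter the proof only through the inclusion $\Lyap(f)\subset\Lyap(g)$, in \cite[Lemma~3.6]{DK}, so it gives strong local rigidity. Our main theorem locates the threshold for this property.

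\begin{mainthm}[The regularity threshold]\label{thm:main}
Let $d\ge2$.
\begin{enumerate}
\item[(a)] If $r>2$, there is a prevalent set $\mathcal G\subset\E_d^r$ of spectrally stable, and hence strongly locally rigid, maps. Moreover, if $g\in\mathcal G$, $\tilde g\in\E_d^r$ and $\tilde g-g\in C^\infty$, then $\tilde g\in\mathcal G$.
\item[(b)] If $1<r<2$, a prevalent $g\in\E_d^r$ is not strongly locally rigid. Every $C^r$-neighborhood of $g$ contains a Cantor set of maps with pairwise distinct marked spectra and with one common length spectrum, which is contained in $\Lyap(g)$. In particular, the maps that are not locally rigid are dense in $\E_d^r$.
\end{enumerate}
\end{mainthm}

Thus one can take $k_0=3$ in the theorem of Drach and Kaloshin, for every degree and without expansion bounds. Part (a) strengthens their conclusion in two further ways. Estimate \eqref{eq:stable} accepts finitely many lengths known with an error, and its exponent cannot be improved (Remark~\ref{rem:rate}). Also, one random perturbation serves all smooth maps at once: the proof gives, for $\mu$-almost every $v$, stability of \emph{every} expanding map $g_0+v$ with $g_0\in C^\infty$.

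In part (b), at most $2(d-1)$ members of the Cantor set lie in one $C^1$ conjugacy class, since this is the number of homeomorphisms commuting with $E_d$.

Part (a) combines a deterministic and a probabilistic statement. Recall from \cite{DK} that $\Lyap(g)$ is \emph{$\beta$-sparse} if $|\ell-\ell'|\ge ce^{-\beta\max\{\ell,\ell'\}}$ for all distinct $\ell,\ell'\in\Lyap(g)$. We use the weaker notion of a \emph{$\beta$-isolated} spectrum (Definition~\ref{def:isolated}). Roughly, it says that if a short random word is inserted into the code of any orbit of length at most $L$, then the new length is usually $e^{-\beta L}$-far from all other lengths.

\begin{mainthm}[Stability under an isolation assumption]\label{thm:stab}
Let $r>\max\{2,1+\beta\}$. If $g\in\E_d^r$ has a $\beta$-isolated or a $\beta$-sparse spectrum, then $g$ is spectrally stable.
\end{mainthm}

For sparse spectra, the corresponding condition in \cite[Theorem~3]{DK} is $r>\max\{2,1+2\beta\log\Omega/\log\Lambda\}$.

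\begin{mainthm}[Prevalence of isolated spectra]\label{thm:prev}
Let $r>2$ and $\beta>r/2$. For a prevalent $g\in\E_d^r$, every $\tilde g\in\E_d^r$ with $\tilde g-g\in C^\infty$ has a $\beta$-isolated spectrum.
\end{mainthm}

The two ranges $\beta<r-1$ and $\beta>r/2$ overlap exactly when $r>2$. Our last result shows that recording periods and multiplicities does not remove the counterexamples below $C^2$.

\begin{mainthm}[Isospectral Cantor families with multiplicities]\label{thm:mult}
Let $1<r<2$. Every $C^r$-neighborhood of $E_d$ contains a Cantor set of maps with pairwise distinct marked spectra, all of which have the same number of cycles of each period and each length.
\end{mainthm}

\begin{remark}[On what remains open]
We do not treat $r=2$. For $r>2$ we do not know whether every map is locally rigid. For $r<2$, rigidity under equality of spectra is shown to fail on a dense set, and we do not know whether it fails on a prevalent one.
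\end{remark}

\subsection{Earlier work}

Marked rigidity of expanding circle maps is due to Shub and Sullivan \cite{SS}, and O'Hare \cite{OH} proved a version with finitely many marked lengths. Besides their rigidity theorem, Drach and Kaloshin constructed arbitrarily close isospectral pairs with different marked spectra \cite[Theorem~1]{DK}. Both members of such a pair vary with the distance, so these examples do not produce a map that fails to be locally rigid.

For negatively curved metrics, DeWitt, Durham, Marshall Reber and O'Hare \cite{DDRO} deduced local unmarked rigidity from exponential sparsity and high regularity. Prevalence of sparsity is proved in \cite{DK2}, and Humbert \cite{Humbert} proved local unmarked rigidity of hyperbolic surfaces. Gaps in length spectra were studied earlier by Dolgopyat and Jakobson \cite{DJ} and by Schenck \cite{Schenck}. Finite Liv\v sic theorems appear in \cite{Katok,GL,DK,DDRO}; for rigidity from incomplete marked data see \cite{Cantrell} and its references.

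Several of our tools have precedents. The barrier function, the use of interpolation to improve a Liv\v sic exponent, and two estimates quoted in Section~\ref{sec:stab} come from \cite{DK}, where the gain from smoothness is credited to \cite{DDRO}. Adjusting lengths one orbit at a time is Schenck's method, and a related construction for circle maps, due to McMullen, is reported in \cite{DK}. Those constructions pull lengths apart, whereas ours makes them coincide. For H\"older potentials on a shift, uncountable isospectral families were found by Pollicott and Weiss \cite{PW}. Theorem~\ref{thm:mult} uses the marker method of symbolic dynamics \cite{Hedlund}; the additional point is continuity on the circle with exponent close to one.

\subsection{Strategy of the proof of Theorem~\ref{thm:main}}

\begin{enumerate}
\item \emph{Replace a long orbit by shorter ones.} Choose $k$ short slots evenly along a periodic code, and modify each of them or not. The alternating sum of a $\theta$-H\"older observable over the $2^k$ resulting orbits is of order $e^{-\theta(1-O(1/k))L}$. The modifications are arbitrary, so we can avoid orbits whose marking has not been recovered.
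\item \emph{Interpolate.} After normalizing both maps to preserve Lebesgue measure, one interpolation inequality turns the exponent $\theta$ into $r-1$. No iterative scheme is needed.
\item \emph{Count near-coincidences against their probability.} Two different orbits of almost equal length $L$ can be told apart at a scale $\rho\gtrsim e^{-L/2}$. For a given orbit, about $\rho e^L$ others require the scale $\rho$. A random $C^r$ perturbation at that scale leaves the two lengths $e^{-\beta L}$-close with probability about $e^{-\beta L}\rho^{1-r}$. The product is exponentially small if $\beta>r/2$.
\item \emph{Below $C^2$, round the lengths.} A $C^r$-small bump can change a length near $L$ by almost $e^{-(r-1)L}$ without touching orbits of smaller period. For $r<2$ this exceeds the gaps of a prevalent spectrum, so all long orbits can be moved, one after another, to prescribed values.
\end{enumerate}

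\subsection{The structure of the paper}
Section~\ref{sec:prelim} contains the preliminaries and the measure $\mu$. The Liv\v sic theorem is proved in Section~\ref{sec:livsic} and Theorem~\ref{thm:stab} in Section~\ref{sec:stab}. Section~\ref{sec:prev} gives Theorems~\ref{thm:prev} and~\ref{thm:main}(a). Section~\ref{sec:counter} gives Theorems~\ref{thm:main}(b) and~\ref{thm:mult}; the bound on gaps that it needs is proved in Appendix~\ref{app}.

\section{Preliminaries on expanding circle maps}\label{sec:prelim}

For $R>1$ put $\Lambda=1+1/R$ and
\[
 \E(R):=\{g\in\E_d^r:g'\ge\Lambda,\ \|g\|_{C^r}\le R\}.
\]
These sets exhaust $\E_d^r$. Unless stated otherwise, $c$, $C$ and implied constants depend only on $d$, $r$, $R$ and the exponents that have been fixed. We write $[\,\cdot\,]_\theta$ for the H\"older seminorm and put $\alpha=\min\{1,r-1\}$.

\subsection{Words, cylinders and lengths}

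Let $g\in\E(R)$, and let $b_0,\dots,b_{d-1}\colon[0,1]\to[0,1]$ be its inverse branches in increasing order. For a word $w=s_1\dots s_p$ with $|w|=p$ letters, put $b_w=b_{s_1}\circ\dots\circ b_{s_p}$ and $I_w=b_w([0,1])$, and let $x_w$ be the fixed point of $b_w$. The \emph{orbit of $w$} is the list $(g^j(x_w))_{0\le j<p}$. Its \emph{entries} are the points $x_{w'}$ for the $p$ cyclic rotations $w'$ of $w$; they are counted with multiplicity. An entry $x_{w'}$ can lie in $\inter I_u$ only if $w'w'w'\dots$ begins with $u$. A nonzero periodic point has only one itinerary.

For a function $D$ on $\Circle$, let $D[w]$ be the sum of $D$ over the orbit of $w$. Put $\lambda[w]=\lambda_g[w]=(\log g')[w]$, so that $\Lyap(g)$ is the set of all $\lambda_g[w]$. Bounded distortion (see \cite[Lemma~3.1]{DK}) gives
\begin{equation}\label{eq:dist}
\begin{gathered}
 C^{-1}e^{-\lambda[w]}\le b_w'\le Ce^{-\lambda[w]},\qquad
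 \bigl|\lambda[ww']-\lambda[w]-\lambda[w']\bigr|\le C,\\
 |w|\log\Lambda\le\lambda[w]\le|w|\log R.
\end{gathered}
\end{equation}
It also gives, for an arc $I\ni x$,
\begin{equation}\label{eq:arc}
 (g^j)'(x)\,|I|\le c\quad\Longrightarrow\quad|g^j(I)|\le C(g^j)'(x)\,|I|.
\end{equation}
Cylinders with the same number of letters have disjoint interiors. Hence, for every arc $I$ and $T\ge1$,
\begin{equation}\label{eq:count}
 \#\{w:\lambda[w]\le T,\ x_w\in I\}\le CT\,(1+|I|e^T).
\end{equation}

For $f,g\in\E(R)$, the marking conjugacy sends the $g$-orbit of $w$ to its $f$-orbit, and by \cite[Proposition~3.5]{DK}
\begin{equation}\label{eq:move}
 \|\phi-\id\|_{C^0}\le R\,\|f-g\|_{C^0}.
\end{equation}
In particular $\dd(f,g)\le C\|f-g\|_{C^1}^\alpha$. If $f-g$ and its derivative vanish on the $g$-orbit of $w$, then $w$ has the same orbit and the same length for both maps.

\subsection{Gluing along the fixed point}

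Let $D$ be $\theta$-H\"older on $\Circle$, $0<\theta\le1$. For $x\in[0,1]$ and a word $w$, put
\[
 \mathcal BD(x):=\sum_{j\ge1}\bigl(D(b_0^j(x))-D(0)\bigr),\qquad
 D\langle w\rangle:=\sum_{j=0}^{|w|-1}D(g^j(z))+\mathcal BD(z),
\]
where $z=b_w(0)$. Note that $\|\mathcal BD\|_{C^\theta([0,1])}\le C[D]_\theta$ and $D\langle w0\rangle=D\langle w\rangle+D(0)$. We write $\lambda\langle w\rangle$ when $D=\log g'$. Finally, put
\[
 \|D\|_*:=\sup_w\frac{|D[w]|}{|w|},\qquad
 \rem(D):=\max_a\sup_{x\in[0,1]}\bigl|D(b_a(x))+\mathcal BD(b_a(x))-\mathcal BD(x)\bigr|.
\]

\begin{lemma}[Gluing]\label{lem:glue}
Let $N\ge1$ and $W=w_10^N\cdots w_k0^N$. Both $D[W]$ and $D\langle W\rangle$ equal
\[
 \sum_{i=1}^kD\langle w_i\rangle+kND(0)+O\bigl(k\Lambda^{-\theta N}[D]_\theta\bigr).
\]
Moreover,
\begin{equation}\label{eq:classical}
 \|D\|_*\le\rem(D)\le2\max_{|w|\le2N+1}|D[w]|+C\Lambda^{-\theta N}[D]_\theta.
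\end{equation}
\end{lemma}

\begin{proof}
Put $z_i=b_{w_i}(0)$. The entry of the orbit of $W$ at position $j$ of $w_i$ shares its first $|w_i|-j+N$ letters with $g^j(z_i)$. For $1\le j\le N$, the entry $j$ steps before $w_i$ shares at least $j+N$ letters with $b_0^j(z_i)$. The resulting errors, and the terms $j>N$ of $\mathcal BD(z_i)$, are bounded by geometric series. This proves the formula for $D[W]$. Its case $k=1$, applied to $w_10^N\cdots w_k$, shows that $D[W]-D\langle W\rangle=O(\Lambda^{-\theta N}[D]_\theta)$.

The first inequality in \eqref{eq:classical} follows by summing along an orbit. For the second, let $x\in I_w$ with $|w|=N$. The function in the definition of $\rem(D)$ has H\"older constant $C[D]_\theta$. Its value at $b_w(0)\in I_w$ is
\[
 D\langle aw\rangle-D\langle w\rangle=D[aw0^N]-D[w0^N]+O(\Lambda^{-\theta N}[D]_\theta).\qedhere
\]
\end{proof}

\subsection{Separation of periodic points}

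\begin{lemma}[Separation]\label{lem:sep}
There is $c_0>0$ such that the following hold for $g\in\E(R)$.
\begin{enumerate}
\item[(i)] If $\dist(x_w,x_{w'})\le c_0e^{-\lambda[w]}$ and $|\lambda[w]-\lambda[w']|\le c_0$, then $|w|=|w'|$ and $x_w=x_{w'}$ in $\Circle$.
\item[(ii)] Every cycle of least period $p\ge2$ and length $\lambda$ has a point $x$ such that no other periodic point of period at most $p$ lies within $c_0e^{-\lambda}/p$ of $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $p=|w|$. By \eqref{eq:arc}, the $j$th iterates of the two points are $Cc_0\Lambda^{j-p}$-close for $j\le p$. So $\log(g^p)'(x_{w'})$ is within $Cc_0^\alpha$ of $\lambda[w]$, and hence of $\lambda[w']$. If $|w'|\ne p$, it would differ from $\lambda[w']$ by at least $\log\Lambda$. Thus $|w'|=p$ for small $c_0$. Now $g^p$ maps the short arc between the two points onto a short arc with the same endpoints. By expansion, the points coincide.

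(ii) Choose $x$ on the cycle so that the arc $(x-1/p,x)$ misses the cycle. Suppose $y=g^q(y)\ne x$, $q\le p$, and $\dist(x,y)\le c_0e^{-\lambda}/p$. The case $q=p$ is excluded as in (i). If $q<p$, then $z=g^q(x)\ne x$, and by \eqref{eq:arc}
\[
 \dist(z,x)\le\dist(g^q(x),g^q(y))+\dist(y,x)\le\frac{Cc_0(g^q)'(x)e^{-\lambda}}p=\frac{Cc_0}{p\,(g^{p-q})'(z)}.
\]
By the choice of $x$, the point $z$ lies to its right. By \eqref{eq:arc} again, $g^{p-q}$ maps $[x,z]$ onto an arc shorter than $1/p$ with right endpoint $x$. Its left endpoint is on the cycle, a contradiction.
\end{proof}

\subsection{Random perturbations}

A \emph{window of order $n$} is an interval $J=[i2^{-n},(i+j)2^{-n}]\subset(0,1)$, where $i,j$ are integers and $1\le j\le n^2$. Let $J^+$ be its closed $2^{1-n}$-neighborhood. Choose a smooth cutoff $\chi_J$ which equals one on $J$, vanishes outside the open $2^{-n}$-neighborhood of $J$, and satisfies $\|\chi_J\|_{C^l}\le C_l2^{ln}$ for all $l$. Put $\psi_J(x)=(x-i2^{-n})\chi_J(x)$, so that $\psi_J'=1$ on $J$ and $\psi_J(0)=0$.

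Let $\omega_J$ be independent random variables, uniform on $[-1,1]$, one for each order and each window of that order. Define
\begin{equation}\label{eq:probe}
 v:=\sum_nv_n,\qquad v_n:=a_n\sum_{J\text{ of order }n}\omega_J\psi_J,\qquad a_n:=n^{-8}2^{-(r-1)n}.
\end{equation}
A point lies in at most $Cn^4$ supports of order $n$, and $\|\psi_J\|_{C^l}\le C_ln^22^{(l-1)n}$. Interpolating if $r$ is not an integer, we get
\begin{equation}\label{eq:vn}
 \|v_n\|_{C^0}\le C2^{-rn},\qquad\|v_n\|_{C^1}\le C2^{-(r-1)n},\qquad\|v_n\|_{C^r}\le Cn^{-2}.
\end{equation}
So $v$ is a continuous function from a compact product of intervals to $X^r$. Its law $\mu$ has compact support. This measure is used in all prevalence statements below.

\section{A finite Liv\v sic theorem with missing data}\label{sec:livsic}

For $m\ge1$, a \emph{marker} is one of the $2^m$ words $0^{m+1}1z1$ with $z\in\{0,1\}^m$. No proper prefix of a marker is also a suffix of it, so two occurrences of the same marker never overlap.

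Given $g$, $L$ and $m$, a \emph{test word} is a word $u01V$, where $u$ is a marker and $\lambda[V]\le L$. A set $\mathcal T$ of test words is \emph{ample} if, for each such $V$, at most $2^{m/2}$ markers $u$ satisfy $u01V\notin\mathcal T$.

\begin{lemma}[Alternating sums]\label{lem:cube}
Let $k\ge3$ and $W=S_1G_1\cdots S_kG_k$, where $\lambda[G_i]\ge\Gamma$ for all $i$. Let $U_1,\dots,U_k$ be any words, possibly empty. For $A\subset\{1,\dots,k\}$, let $W_A$ be obtained from $W$ by replacing $S_i$ with $U_i$ for $i\in A$. Then
\[
 \Bigl|\sum_A(-1)^{|A|}D[W_A]\Bigr|\le C_k\max_A|W_A|\;e^{-\theta(k-2)\Gamma}[D]_\theta.
\]
\end{lemma}

\begin{proof}
Indices are taken modulo $k$. Write $D[W_A]=\sum_iD_i(A)$, where $D_i(A)$ is the contribution of the positions in the $i$th block, $S_iG_i$ or $U_iG_i$. Fix $i$, and pair each $A$ with the set $A'$ that differs from it only in the element $i-1$. The two have opposite signs and the same $i$th block. Starting from a position in that block, the two itineraries agree until block $i-1$ is reached. So their common prefix contains $G_{i+1},\dots,G_{i-2}$. By \eqref{eq:dist}, the two entries are $C_ke^{-(k-2)\Gamma}$-close. Sum over the positions, the pairs and $i$.
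\end{proof}

\begin{theorem}[Finite Liv\v sic theorem for ample sets]\label{thm:livsic}
Let $g\in\E(R)$, $0<\theta\le1$ and $k\ge6$. There are $\tau_k,C_k>0$ such that for all large $L$, all $m$ with $2k<m\le\tau_kL$, every ample set $\mathcal T$ and every $\theta$-H\"older $D$,
\[
 \|D\|_*\le C_k\Bigl(\max_{w\in\mathcal T}|D[w]|+Le^{-\theta(1-5/k)L}[D]_\theta\Bigr).
\]
\end{theorem}

\begin{proof}
Denote the bracket by $E$. Put $T_0=(1-2/k)L$ and $K=3\log R/\log\Lambda$. We claim that
\begin{equation}\label{eq:claim}
 |D[W]|\le C_kE\qquad\text{whenever }\lambda[W]\le KL.
\end{equation}
The theorem then follows from \eqref{eq:classical} with $N=\lceil L/\log\Lambda\rceil$.

Let $T=\lambda[W]$. If $T<T_0$, some power $W^j$ has length in $[T_0,2T_0]$, and $|D[W]|\le|D[W^j]|$. So assume $T_0\le T\le KL$. By \eqref{eq:dist} we can write $W=S_1G_1\cdots S_kG_k$ with
\[
 \lambda[S_i]=T/k^2+O_k(1),\qquad\lambda[G_i]=T/k-T/k^2+O_k(1).
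\]
We have $(k-2)(1/k-1/k^2)T_0\ge(1-5/k)L$. Since $W_\varnothing=W$, Lemma~\ref{lem:cube} gives, for any $U_i$ with at most $L$ letters,
\begin{equation}\label{eq:reduce}
 |D[W]|\le2^k\max_{A\ne\varnothing}|D[W_A]|+C_kE.
\end{equation}

Suppose first that $T\le L$. Take $U_i=u_i01$ with independent uniformly random markers $u_i$. If $i\in A$, then $W_A$ is a rotation of $u_i01V$, where $V$ does not depend on $u_i$. For small $\tau_k$,
\[
 \lambda[V]\le(1-k^{-2})L+C_km\le L.
\]
So $u_i01V\notin\mathcal T$ with probability at most $2^{-m/2}<2^{-k}$. Hence for some choice of the markers every $W_A$ with $A\ne\varnothing$ has a rotation in $\mathcal T$. Then \eqref{eq:reduce} gives \eqref{eq:claim}.

If $T>L$, take all $U_i$ empty. For $A\ne\varnothing$ and large $L$ we have $T_0\le\lambda[W_A]\le(1-\frac1{2k^2})T$. Thus \eqref{eq:reduce} reduces the claim to the previous case in a number of steps that depends only on $k$ and $K$.
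\end{proof}

\section{Proof of Theorem~\ref{thm:stab}}\label{sec:stab}

\begin{definition}\label{def:isolated}
Given $\beta>0$, $L$ and $m$, call a test word $w$ \emph{isolated} if no element of $\Lyap(g)$ other than $\lambda[w]$ lies within $e^{-\beta L}$ of $\lambda[w]$. The spectrum of $g$ is \emph{$\beta$-isolated} if the following holds for every sufficiently small rational $\tau>0$: for all large integers $L$ and $m=\lceil\tau L\rceil$, the isolated test words form an ample set.
\end{definition}

Test words have length at most $L+C_0m$, where $C_0=C_0(R)$. So a $\beta$-sparse spectrum is $\beta'$-isolated for every $\beta'>\beta$, and it suffices to treat isolated spectra. In this section $r>2$, and constants may depend on the fixed map $g$.

\subsection{Normalization and interpolation}

We recall two classical facts \cite{Baladi,PP}. First, each $f\in\E(R)$ has an invariant probability density $\varrho_f\in C^{r-1}$ with $\varrho_f\ge c$ and $\|\varrho_f\|_{C^{r-1}}\le C$. Conjugation by $x\mapsto\int_0^x\varrho_f$ turns $f$ into a map that preserves Lebesgue measure. This map belongs to $\E(R')$, where $R'$ depends only on $R$; it is expanding because the derivatives of its inverse branches sum to one. The conjugation changes none of the numbers $\lambda_f[w]$. Second, if $g$ preserves Lebesgue measure and $\mathcal Ph=\sum_ab_a'\cdot h\circ b_a$, then for some $q<1$
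\begin{equation}\label{eq:RPF}
 \Bigl\|\mathcal P^nh-\int_0^1h\Bigr\|_{C^0}\le Cq^n\|h\|_{C^\theta([0,1])}.
\end{equation}

For $f,g\in\E(R)$ put $D=\log f'\circ\phi-\log g'$. Then $D[w]=\lambda_f[w]-\lambda_g[w]$ and $\|D\|_*=\dd(f,g)$. Fix $0<\theta<\min\{1,r-2\}$ with $R^\theta<\Lambda$. We use Lemma~3.8 and Theorem~5.5 of \cite{DK}, which give respectively
\begin{equation}\label{eq:DK}
 \|\phi-\id\|_{C^\theta}\le C\|f-g\|_{C^1},\qquad\|f-g\|_{C^1}\le C\|D\|_{C^0},
\end{equation}
the second when $\|D\|_{C^0}$ is small.

\begin{lemma}[Interpolation]\label{lem:interp}
Let $1<s<r-1$. If $f,g\in\E(R)$ preserve Lebesgue measure and $\dd=\dd(f,g)$ is small, then
\[
 \|f-g\|_{C^1}\le C\dd\log^2\dd,\qquad[D]_\theta\le C_s\,\dd^{1-\theta/s}.
\]
In particular, $f=g$ if $\dd=0$.
\end{lemma}

\begin{proof}
Put $B=\mathcal BD$ and $\rho=\rem(D)$. By \eqref{eq:DK}, $[D]_\theta$ and $\|B\|_{C^\theta}$ are bounded. Since $f$ preserves Lebesgue measure,
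\[
 \mathcal P(e^{-D})(x)=\sum_a\frac1{f'(\phi(b_a(x)))}=1.
\]
By the definition of $\rho$, this gives $e^{-\rho}e^B\le\mathcal P(e^B)\le e^\rho e^B$. Iterating, we obtain $|\log\mathcal P^n(e^B)-B|\le n\rho$. By \eqref{eq:RPF}, the oscillation of $B$ is at most $2n\rho+Cq^n$. Using \eqref{eq:classical} with $N=n$, we get
\[
 \|D\|_{C^0}\le(2n+1)\rho+Cq^n\le C\bigl(n^2\dd+n\Lambda^{-\theta n}+q^n\bigr).
\]
Take $n$ to be a large multiple of $|\log\dd|$, or let $n\to\infty$ if $\dd=0$. With \eqref{eq:DK}, this proves the first estimate.

For the second, put $F=\log f'$ and $h=\phi-\id$, and write $D=(F-\log g')+(F\circ\phi-F)$. The function $x\mapsto F(x+t)-F(x)$ has $\theta$-H\"older constant at most $|t|[F']_\theta$. Therefore
\[
 [F\circ\phi-F]_\theta\le\|F'\|_{C^0}[h]_\theta+[F']_\theta\|h\|_{C^0}\le C\|f-g\|_{C^1}.
\]
By the interpolation inequality between $C^1$ and $C^r$,
\[
 [F-\log g']_\theta\le C\|f-g\|_{C^{1+\theta}}\le C\|f-g\|_{C^1}^{1-\theta/(r-1)}.
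\]
The logarithm in the first estimate is absorbed because $s<r-1$.
\end{proof}

\subsection{The stability estimate}

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
We may assume $\max\{1,\beta\}<\kappa<r-1$. If $\eps$ is small, then $f$ and $g$ lie in a common class $\E(R)$, and $\dd=\dd(f,g)\le C\eps$. After enlarging $R$, we may assume that both preserve Lebesgue measure. We may also assume $\dd>0$.

Choose $s<r-1$, $k\ge6$ and $\kappa_1$ with $\kappa<\kappa_1<s(1-5/k)$. Then choose $\tau<\tau_k$ as in Definition~\ref{def:isolated}, with $1+2C_0\tau\le\kappa_1/\kappa$.

Let $L\ge L_0$ be an integer with $\dd\le e^{-\kappa L}$, where $L_0$ is large and independent of $f$. For an isolated test word $w$,
\[
 |\lambda_f[w]-\lambda_g[w]|\le CL\dd<\tfrac12e^{-\beta L}.
\]
So $\lambda_g[w]$ is the point of $\Lyap(g)$ nearest to $\lambda_f[w]$. Also $\lambda_f[w]\le\kappa_1L/\kappa$. Hence $|D[w]|\le\eta:=\eta_{\kappa_1L/\kappa}(f,g)$. Theorem~\ref{thm:livsic} and Lemma~\ref{lem:interp} give
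\[
 \dd\le C\eta+CLe^{-\theta(1-5/k)L}\,\dd^{1-\theta/s}.
\]
One of the two terms is at least $\dd/2$. If it is the second, then $\dd\le(2CL)^{s/\theta}e^{-s(1-5/k)L}$. In both cases,
\begin{equation}\label{eq:step}
 \dd\le C\bigl(\eta_{\kappa_1L/\kappa}(f,g)+e^{-\kappa_1L}\bigr).
\end{equation}

Now let $L'>0$ be arbitrary. Put $L_1=\lfloor\kappa L'/\kappa_1\rfloor$ and $L_2=\lfloor|\log\dd|/\kappa\rfloor$. For small $\eps$ we have $L_2\ge L_0$. If $L_1<L_0$, then \eqref{eq:stable} holds at $L'$ after increasing $C$. Otherwise apply \eqref{eq:step} with $L=\min\{L_1,L_2\}$:
\[
 \dd\le C\bigl(\eta_{L'}(f,g)+e^{-\kappa L'}+\dd^{\kappa_1/\kappa}\bigr).
\]
For small $\eps$, the last term is absorbed into the left side.
\end{proof}

\begin{remark}[The exponent is optimal]\label{rem:rate}
No map satisfies \eqref{eq:stable} with $\kappa>r-1$. Let $w=0^n1$. Add to $g$ a bump centered at $x_{w01}$, of radius $\rho=c|I_w|$, with value zero and slope $c\rho^{r-1}$ at its center. The resulting maps $f$ are bounded in $C^r$ and tend to $g$ in $C^1$. An orbit entering $\inter I_w$ has period at least $|w|$, and so has length greater than $L:=\lambda_g[w]-C$. Thus $\eta_L(f,g)=0$, whereas the word $w01$ shows that $\dd(f,g)\ge ce^{-(r-1)L}/L$.
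\end{remark}

\section{Proofs of Theorems~\ref{thm:prev} and~\ref{thm:main}(a)}\label{sec:prev}

Fix $r>2$, $\beta>r/2$ and $R$. In this section $m=\lceil\tau L\rceil$, the constants $C$ do not depend on $\tau$, and $L$ is large in terms of $\tau$. Powers of $L$ can therefore be absorbed into $e^{Cm}$.

A \emph{partner} of a word $w$ is a word $w'$ that is not a rotation of $w$ and satisfies $|\lambda[w]-\lambda[w']|\le2e^{-\beta L}$. Call $g$ \emph{crowded at level $L$} if there is a word $V$ with $\lambda[V]\le L+1$ such that $u01V$ has a partner for more than $2^{m/2}$ markers $u$.

\begin{prop}[Crowded maps are rare]\label{prop:crowded}
There is $\tau_0(R)>0$ such that, for $\tau<\tau_0(R)$, all large $L$ and all $g_*\in E_d+X^r$,
\[
 \mu\{v:g_*+v\text{ belongs to }\E(R)\text{ and is crowded at level }L\}\le\exp(-2^{m/4}).
\]
\end{prop}

\subsection{A window for each comparison}

A window $J$ of order $n$ \emph{separates} $w$ and $w'$ if their orbits have different numbers of entries in $J$, and no entry of either is within $2^{1-n}$ of an endpoint of $J$.

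\begin{lemma}[Separating window]\label{lem:window}
Let $g\in\E(R)$ and $w=u01V$, where $\lambda[V]\le L+1$ and the marker $u$ does not occur in $01V$. Let $w'$ be a partner of $w$. After rotating $w'$, there is a window $J$ of some order $n$ that separates $w$ and $w'$ and satisfies
\begin{equation}\label{eq:window}
 e^{-L/2-Cm}\le2^{-n}\le\Lambda^{-m},\qquad\dist(x_w,x_{w'})\le e^{Cm}2^{-n}.
\end{equation}
Moreover, every periodic orbit that meets $J^+$ also meets $\inter I_u$.
\end{lemma}

\begin{proof}
We begin with an observation. Let $\xi$ be an entry of the orbit of $w$, and let $(\xi-\rho,\xi+\rho)\subset(0,1)$, with $\rho\le\Lambda^{-m}$. Then there is a window $J\ni\xi$ of order $n$ such that $2^{-n}\ge\rho/L^2$, $J^+\subset(\xi-\rho,\xi+\rho)$, and no entry of the two orbits is within $2^{1-n}$ of its endpoints. Indeed, there are $P\le CL$ entries, and each is within $2^{1-n}$ of at most five points of $2^{-n}\mathbb Z$. Take the least $n$ with $(5P+4)2^{-n}\le\rho$, and choose the endpoints among the first $5P+1$ grid points on either side of $\xi$. This is a window because $n\ge c\tau L$, so that $10P+2\le n^2$.

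The point $x=x_w$ lies in $I_{u01}$, so its distance from the endpoints of $I_u$ is at least $c|I_u|\ge e^{-Cm}$. It is the only entry of the orbit of $w$ in $\inter I_u$, because $u$ does not overlap itself and does not occur in $01V$. The observation gives a window $J_0\ni x$ of order $n_0$, with $J_0^+\subset\inter I_u$ and $2^{-n_0}\ge e^{-Cm}$. If the orbit of $w'$ does not have exactly one entry in $J_0$, take $J=J_0$.

Otherwise, rotate $w'$ so that this entry is $y=x_{w'}$. If $|x-y|\ge e^{-L/2}$, apply the observation at $x$ with $\rho=\min\{2^{-n_0},|x-y|\}$. The resulting window contains one entry of the first orbit and none of the second, and it satisfies \eqref{eq:window}.

Finally, suppose $|x-y|<e^{-L/2}$. Let $Q$ be a common suffix of the left-infinite words $\cdots ww$ and $\cdots w'w'$. Then $b_Q(x)$ and $b_Q(y)$ are entries of the two orbits, at distance at most $Ce^{-\lambda[Q]-L/2}$. Since $w'$ is not a rotation of $w$, the conclusion of Lemma~\ref{lem:sep}(i) fails for the corresponding rotations. Hence
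\[
 \lambda[Q]\le\lambda[w]-L/2+C\le L/2+Cm.
\]
So $\cdots ww$ has a suffix $Q'$ that is not a suffix of $\cdots w'w'$, with $\lambda[Q']\le L/2+Cm$.

An entry lying in $b_{Q'}(J_0)$ has an itinerary beginning with $Q'$, and it reaches $J_0$ after $|Q'|$ steps. Each of the two orbits has only one entry in $J_0$. Thus $b_{Q'}(J_0)$ contains exactly one entry $\xi=b_{Q'}(x)$ of the first orbit and none of the second. By \eqref{eq:dist}, it contains an interval of radius $e^{-L/2-Cm}$ about $\xi$. Apply the observation to this interval.

In all three cases an iterate of $g$ maps $J^+$ into $\inter I_u$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:crowded}}

Put $N=\lceil2^{m/4}\rceil$. For $n$ in the range \eqref{eq:window}, a \emph{configuration of order $n$} for $g$ consists of a word $V$ with $\lambda[V]\le L+1$ and of triples $(u_i,w_i',J_i)$, $1\le i\le N$, such that:
\begin{enumerate}
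\item[(i)] $u_i$ is a marker, $w_i'$ is a partner of $w_i=u_i01V$, and $\dist(x_{w_i},x_{w_i'})\le e^{Cm}2^{-n}$;
\item[(ii)] $J_i$ is a window of order $n$ that separates $w_i$ and $w_i'$;
\item[(iii)] the orbits of $w_i$ and $w_i'$ miss $J_j^+$ for all $j>i$.
\end{enumerate}

\emph{A crowded map has a configuration.} Take $V$ as in the definition of crowded, and discard the at most $CL$ markers that occur in $01V$. Choose markers with partners one at a time, and apply Lemma~\ref{lem:window} to each. After each choice, discard the at most $CL$ markers $u$ for which $\inter I_u$ meets one of the two orbits just chosen. This yields at least $2^{m/2}/(CL)$ triples satisfying (iii). Their orders are at most $2L$ if $\tau$ is small, so $N$ of them have the same order.

\emph{Freezing the other orders.} Fix $n$ and condition on $v_l$ for all $l\ne n$. Put $\bar g=g_*+v-v_n$. We may assume that $\bar g+v_n\in\E(R)$ for some value of $v_n$. Then $\bar g+v_n\in\E(2R)$ for all values, by \eqref{eq:vn}. As $v_n$ varies, \eqref{eq:move} and \eqref{eq:vn} show that periodic points move by at most $C2^{-rn}<2^{-n-1}$. Lengths of words with at most $CL$ letters change by at most one.

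Call the data $(V,(u_i,w_i',J_i)_{i\le N})$ \emph{admissible} if they form a configuration for some value of $v_n$. We count them using \eqref{eq:count} for $\bar g$. There are at most $e^{2L}$ choices of $V$. For each $i$ there are $2^m$ choices of $u_i$, then at most $e^{L+Cm}2^{-n}$ choices of $w_i'$, and then at most $CLn^4$ choices of $J_i$. So the number of admissible data is at most
\begin{equation}\label{eq:number}
 e^{2L}\bigl(e^{L+Cm}2^{-n}\bigr)^N.
\end{equation}

\emph{The probability of given data.} Fix admissible data, and put $\Delta_i=\lambda[w_i]-\lambda[w_i']$. For every value of $v_n$, each entry of the $i$th pair of orbits lies either in $J_i$ or outside the support of $\psi_{J_i}$. The two numbers of entries in $J_i$ are different and do not depend on $v_n$. These orbits also miss the support of $\psi_{J_j}$ for $j>i$. So the windows $J_i$ are distinct, and $\Delta_i$ does not depend on $\omega_{J_j}$ for $j>i$.

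Change $\omega_{J_i}$ by $t$, so that a map $g$ becomes $g_t=g+ta_n\psi_{J_i}$. An entry $\xi$ moves to a point $\xi_t$ with $|\xi_t-\xi|\le C|t|a_nn^22^{-n}$. Since $\log g_t'$ has a bounded Lipschitz constant,
\[
 \log g_t'(\xi_t)-\log g'(\xi)=\log\Bigl(1+\frac{ta_n\psi_{J_i}'(\xi)}{g'(\xi)}\Bigr)+O\bigl(|t|a_nn^22^{-n}\bigr).
\]
The logarithm vanishes if $\xi\notin J_i$. If $\xi\in J_i$, it equals $ta_n/g'(\zeta)+O(|t|a_nn^22^{-n})$, where $\zeta$ is the midpoint of $J_i$. There are at most $CL$ entries, and $Ln^22^{-n}\to0$. Hence $\Delta_i$ changes by at least $|t|a_n/(4R)$ in absolute value.

Consequently, for fixed values of the other variables, $|\Delta_i|\le2e^{-\beta L}$ holds on a set of $\omega_{J_i}$ of measure at most $Ce^{-\beta L}/a_n$. Integrate successively in $\omega_{J_N},\dots,\omega_{J_1}$. The data form a configuration with probability at most $(Ce^{-\beta L}/a_n)^N$.

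We multiply by \eqref{eq:number} and use $2^{(r-2)n}\le e^{(r-2)L/2+Cm}$. Summing over $n$, we bound the probability in the proposition by
\[
 2Le^{2L}\max_n\bigl(e^{Cm}e^{(1-\beta)L}2^{(r-2)n}\bigr)^N\le2Le^{2L}\exp\bigl(N(Cm-(\beta-r/2)L)\bigr).
\]
This is at most $e^{-N}$ if $\tau$ is small and $L$ is large.\qed

\subsection{All smooth perturbations at once}

\begin{proof}[Proof of Theorem~\ref{thm:prev}]
Fix integers $R,B$ and a rational $\tau<\tau_0(2R)$. Choose an integer $k>r$ with $2\beta/(k-1)\le\tau/8$. By the Kolmogorov--Tikhomirov bound \cite{KT}, the set $\{h\in C^k:h(0)=0,\ \|h\|_{C^k}\le B\}$ contains a $\delta$-net for the $C^1$ norm with at most $\exp(C_{k,B}\delta^{-1/(k-1)})$ elements. Let $\mathcal H_L$ be such a net for $\delta=e^{-2\beta L}$. Then $\#\mathcal H_L\le\exp(C_{k,B}e^{\tau L/8})$.

Let $\mathcal N(R,\tau,B)$ be the set of $g\in E_d+X^r$ such that, for infinitely many $L$, some $g+h'$ with $h'\in\mathcal H_L$ belongs to $\E(2R)$ and is crowded at level $L$. This is a Borel set. Since $e^{1/8}<2^{1/4}$, Proposition~\ref{prop:crowded} and the Borel--Cantelli lemma show that all its translates are $\mu$-null. The same holds for the countable union $\mathcal N$ of these sets.

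Let $g\notin\mathcal N$, and let $\tilde g=g+h\in\E(R)$ with $h\in C^\infty$. Given $\tau$ as above, take $B\ge\|h\|_{C^k}$, and let $h'\in\mathcal H_L$ approximate $h$. By interpolation $\|h-h'\|_{C^r}\to0$ as $L\to\infty$. So for large $L$ the map $g+h'$ belongs to $\E(2R)$ and is not crowded. Words with at most $CL$ letters have the same lengths for $\tilde g$ and $g+h'$, up to $CLe^{-2\beta L}$. Hence a test word that is not isolated for $\tilde g$ has a partner for $g+h'$. It follows that the isolated test words of $\tilde g$ form an ample set.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Choose $\beta\in(r/2,r-1)$. Let $\mathcal G$ be the set of all maps with the property in Theorem~\ref{thm:prev}. It is prevalent and closed under smooth perturbations, and its elements are spectrally stable by Theorem~\ref{thm:stab}.
\end{proof}

\section{Counterexamples below $C^2$ (Proofs of Theorems~\ref{thm:main}(b) and~\ref{thm:mult})}\label{sec:counter}

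From now on $r=1+\alpha$ with $0<\alpha<1$.

\subsection{First mechanism: rounding the lengths}

The following statement is proved in Appendix~\ref{app}.

\begin{prop}[Prevalence of dense spectra]\label{prop:dense}
Let $\alpha<\beta<1$. For a prevalent $g\in\E_d^r$ there is an integer $m$ with the following property. Every sufficiently large $T$ is within $e^{-\beta T}$ of $\lambda[w]$ for some word $w$ such that $www\dots$ does not contain $1^{m+2}$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Let $g\in\E(R)$ be as in Proposition~\ref{prop:dense}. Constants may depend on $g$.

\emph{A set that will not be perturbed.} Let $\zeta$ be the midpoint of $I_{1^{m+2}}$. Its iterated preimages are dense. So there is an open interval $H$ with $\zeta\in H\subset I_{1^{m+2}}$ whose endpoints are iterated preimages of $\zeta$. The set $K$ of points whose forward orbits avoid $H$ is compact and forward invariant. It misses the closure of $H$, so $\dist(K,H)>0$. Let $S$ be the set of lengths of the words whose orbits lie in $K$. It is closed under multiplication by positive integers, and $\dist(T,S)\le e^{-\beta T}$ for large $T$.

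\emph{One period at a time.} Fix a large $p_0$ and put $f_{p_0}=g$. Suppose that $f_p\in\E(2R)$ is close to $g$, and that $f_p-g$ and its derivative vanish on $K$. Let $\gamma$ be a cycle of $f_p$ of least period $p$ that is not contained in $K$, and let $\lambda_\gamma$ be its length. The corresponding cycle of $g$ meets $H$. By \eqref{eq:move}, some point of $\gamma$ is at distance at least $c$ from $K$. Since $f_p(K)\subset K$, \eqref{eq:arc} shows that all points of $\gamma$ are at distance at least $ce^{-\lambda_\gamma}$ from $K$.

Put $\rho_\gamma=ce^{-\lambda_\gamma}/p$ with a small $c$. By Lemma~\ref{lem:sep}(ii), there is $x_\gamma\in\gamma$ whose $2\rho_\gamma$-neighborhood misses $K$ and all other periodic points of period at most $p$. Fix $\psi\in C_c^\infty((-1,1))$ with $\psi(0)=0$ and $\psi'(0)=1$, and define
\[
 f_{p+1}(x):=f_p(x)+\sum_\gamma t_\gamma\rho_\gamma\,\psi\Bigl(\frac{x-x_\gamma}{\rho_\gamma}\Bigr).
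\]
The supports are disjoint and miss $K$, which contains $0$. No periodic point of period at most $p$ moves. The length of $\gamma$ increases by $\log(1+t_\gamma/f_p'(x_\gamma))$, and cycles of smaller period keep their lengths.

Choose $t_\gamma$ so that the new length of $\gamma$ is one of the two smallest elements of $S$ above $\lambda_\gamma$. For either choice $|t_\gamma|\le Ce^{-\beta\lambda_\gamma}$. As the supports are disjoint,
\begin{equation}\label{eq:sum}
 \|f_{p+1}-f_p\|_{C^r}\le C\max_\gamma|t_\gamma|\rho_\gamma^{-\alpha}\le Cp\max_\gamma e^{-(\beta-\alpha)\lambda_\gamma}\le Cpe^{-cp}.
\end{equation}
So for large $p_0$ the construction continues indefinitely, and $f_p$ converges to a map $f$ in any prescribed $C^r$-neighborhood of $g$.

\emph{The family.} The spectrum of $f$ is the union of $S$ and of the multiples of the lengths of the $g$-cycles of least period below $p_0$. It is contained in $\Lyap(g)$ and does not depend on the choices. We made one binary choice for each of infinitely many cycles, and $f$ depends continuously on these choices by \eqref{eq:sum}. Two different sequences of choices give different marked lengths at the first period where they differ. Hence the maps $f$ form the required Cantor set. Each of them is a limit of the others, so none is locally rigid.
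\end{proof}

\subsection{Second mechanism: exchanging return words}

\begin{proof}[Proof of Theorem~\ref{thm:mult}]
In this proof, cylinders and orbits refer to the linear map $E_d$. Choose $m\ge2$ with $\theta:=1-1/m>\alpha$, and put $M=01^m$. Call a word \emph{free} if it does not contain $M$; the empty word is allowed. Two occurrences of $M$ cannot overlap. So a cyclic word containing $M$ has a unique cyclic decomposition $Mw_1Mw_2\cdots Mw_k$ with free $w_i$.

Let $F$ be the distribution function of a random point whose base-$d$ digits are zero at positions $0,m,2m,\dots$ and are independent and uniform elsewhere. A cylinder with $jm$ letters has probability at most $d^{-\theta jm}$, so $F$ is $\theta$-H\"older. It is constant on every cylinder $I_{wM}$ and equals one on $I_1$. Put $\chi=F(1-F)$, and let $\chi_w$ be its value on $I_{wM}$. Then $\chi(0)=\chi(1)=0$, and $\chi_w=0$ if $w$ begins with $1$. The cylinders $I_{wM}$ with free $w$ have dense union, so $\chi_{w_*}\ne0$ for some free $w_*$.

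For $n\ge1$ and $e\in\{0,1\}$, let $w_{n,e}$ be the free word $10^ne0$. Let $D_{n,e}$ equal $\chi\circ b^{-1}_{Mw_{n,e}M}$ on $I_{Mw_{n,e}M}$ and zero elsewhere. This is a $\theta$-H\"older function on $\Circle$ of norm at most $Cd^n$. For $\mathbf e=(e_n)\in\{0,1\}^{\mathbb N}$ and small $\eps>0$, put
\[
 \Phi_{\mathbf e}:=\eps\sum_nd^{-2n}D_{n,e_n}.
\]
Its sum over a cyclic word without $M$ is zero. Otherwise, with indices modulo $k$,
\begin{equation}\label{eq:return}
 \Phi_{\mathbf e}[Mw_1\cdots Mw_k]=\eps\sum_nd^{-2n}\sum_{i:\,w_i=w_{n,e_n}}\chi_{w_{i+1}}.
\end{equation}
Given $\mathbf e$ and $\mathbf e'$, exchange $w_{n,0}$ and $w_{n,1}$ among the $w_i$ for every $n$ with $e_n\ne e_n'$. This is a bijection of the cycles that preserves periods. It changes none of the numbers $\chi_{w_i}$, because the exchanged words begin with $1$. By \eqref{eq:return}, it carries the periodic sums of $\Phi_{\mathbf e}$ to those of $\Phi_{\mathbf e'}$. In particular, all $\Phi_{\mathbf e}$ have the same topological pressure $P=\log d+O(\eps)$.

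By the Ruelle--Perron--Frobenius theorem \cite{PP}, there is a unique probability measure with respect to which $E_d$ has Jacobian $e^{P-\Phi_{\mathbf e}}$. It has full support and no atoms. Let $h_{\mathbf e}$ be its distribution function, and put $f_{\mathbf e}=h_{\mathbf e}\circ E_d\circ h_{\mathbf e}^{-1}$. Then $f_{\mathbf e}$ is $C^1$ and
\[
 \log f_{\mathbf e}'=P-\Phi_{\mathbf e}\circ h_{\mathbf e}^{-1}.
\]
So all $f_{\mathbf e}$ have the same number of cycles of each period and length. Their marked spectra are distinct, since by \eqref{eq:return} the length of the word $Mw_{n,0}Mw_*$ determines $e_n$.

Cylinders of $f_{\mathbf e}$ with $j$ letters have length at least $(de^{C\eps})^{-j}$. Hence $h_{\mathbf e}^{-1}$ is H\"older with exponent $1-O(\eps)$ and a bounded constant. For small $\eps$ this gives $\|f_{\mathbf e}-E_d\|_{C^{r'}}\le C\eps$ with a fixed $r'>r$. By uniqueness of the measure, $\mathbf e\mapsto f_{\mathbf e}$ is continuous in $C^0$, and so, by interpolation, in $C^r$. Its image is the required Cantor set.
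\end{proof}

\appendix

\section{Prevalence of dense spectra (Proof of Proposition~\ref{prop:dense})}\label{app}

Fix $R$, a map $g_*\in E_d+X^r$, and numbers $\beta<\beta_1<s<1$. A \emph{block} is a word with $m$ letters that begins with $0$. For a map in $\E(2R)$, give a block $b$ the probability $|I_b|/|I_0|$. For a concatenation $V$ of $j$ blocks, let $\nu(V)$ be the product of their probabilities. By \eqref{eq:dist}, $\nu(V)\le C^je^{-\lambda[V]}$ and $\lambda[V]\ge cjm$, with constants independent of $m$. We fix $m\ge2$ so large that
\begin{equation}\label{eq:nu}
 \nu(V)\le e^{-s\lambda[V]}
\end{equation}
for all such $V$. A concatenation of blocks has no $m$ consecutive ones. Below, $L$ is a large integer and $N=\lceil\sqrt L\rceil$.

\subsection{Filling a short interval}

\begin{lemma}\label{lem:fill}
Let $u=01^m0$ or $u=01^{m+1}0$. Outside an event of probability at most $e^{-L}$, the following holds. If $g=g_*+v\in\E(R)$, there is $T_*=L+O(\sqrt L)$ such that for every word $Y$ with $|Y|\le L^2$ for which $0Y0$ does not contain $u$, and every $|t|\le e^{-L^{1/3}}$, some concatenation of blocks $V$ with $|V|\le CL$ satisfies
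\[
 \bigl|\lambda[u01V0^NY0^N]-T_*-\lambda\langle Y\rangle-t\bigr|\le2e^{-\beta_1L}.
\]
\end{lemma}

\begin{proof}
\emph{The scales.} Choose $0<\eps<\alpha$ with $(1+\eps)\beta_1<s$. Put $n_1=\lceil L^{1/3}\rceil$, $n_{j+1}=\lfloor(1+\eps)n_j\rfloor$ and $A_j=a_{n_j}$, with $a_n$ as in \eqref{eq:probe}. Let $l=O(\log L)$ be the first index with $A_l\le e^{-\beta_1L}$. Put $\rho_j=\max\{2^{-n_j},e^{-L}\}$. For $j<l$ and large $L$,
\begin{equation}\label{eq:scales}
 A_{j+1}\ge A_j^{1+\eps}\ge\rho_j^{(1+\eps)\beta_1}.
\end{equation}

\emph{The order in which the variables are revealed.} First condition on $v_n$ for $n<n_1$. We may assume that some choice of the remaining variables gives a map in $\E(R)$. Then all choices give maps in $\E(2R)$, and their cylinders $I_u$ and $I_{u01}$ differ by $o(1)$ as $L\to\infty$. So there is a closed interval $Z$ that, for all these maps, lies in $\inter I_u$ and contains the $c$-neighborhood of $I_{u01}$.

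Call a window \emph{active} if, for some $j<l$, it has order $n_j$ and length $2^{-n_j}$, and its bump is supported in $Z$. Condition also on all variables of inactive windows. Let $g_1$ be the map in which the active variables are set to zero. Let $v^{(j)}$ be the sum of the active terms of order $n_j$, and put $g_{j+1}=g_j+v^{(j)}$. Then $g_l=g$, and $v^{(j)}$ is independent of $g_j$.

\emph{The candidates.} Define $\nu$ using $g_1$. Concatenate independent random blocks until $\lambda_{g_1}[V]\ge L$ for the first time. This gives a finite set $\mathcal V$ of words with $\lambda_{g_1}[V]=L+O(1)$, on which $\nu$ is a probability measure. Put $\sigma=1/(8R)$. By the pigeonhole principle, there is $T_*=L+O(\sqrt L)$ such that
\begin{equation}\label{eq:start}
 \nu\bigl\{V\in\mathcal V:\bigl|\lambda_{g_1}\langle u01V\rangle+2N\lambda_{g_1}[0]-T_*\bigr|\le\sigma A_1/3\bigr\}\ge cA_1.
\end{equation}

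Fix $Y$ and $t$. The orbits of the words $Y0^n$, $n\ge1$, miss $\inter I_u$, so $\lambda\langle Y\rangle$ is the same for all $g_j$ by Lemma~\ref{lem:glue}. Put $T=T_*+\lambda\langle Y\rangle+t$, $W_V=u01V0^NY0^N$ and
\[
 \mathcal V_j:=\{V\in\mathcal V:|\lambda_{g_j}[W_V]-T|\le\sigma A_j\}.
\]
Both $|t|$ and the gluing error $O(e^{-cN})$ are $o(A_1)$. So \eqref{eq:start} gives $\nu(\mathcal V_1)\ge cA_1$. We claim that there is $c_1\in(0,c)$ such that for $j<l$, conditionally on $g_j$,
\begin{equation}\label{eq:survive}
 \nu(\mathcal V_j)\ge c_1^jA_j\quad\Longrightarrow\quad
 \mathbb P\bigl\{\nu(\mathcal V_{j+1})<c_1^{j+1}A_{j+1}\bigr\}\le e^{-L^3}.
\end{equation}

\emph{One candidate.} Let $V\in\mathcal V_j$, and let $\xi_V=x_{W_V}\in I_{u01V}$ be computed for $g_j$. It is the only entry of the orbit of $W_V$ in $\inter I_u$. When $v^{(j)}$ is added, each of the $O(L^2)$ entries moves by at most $CA_j2^{-n_j}$. Therefore
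\[
 \lambda_{g_{j+1}}[W_V]=\lambda_{g_j}[W_V]+\frac{(v^{(j)})'(\xi_V)}{g_j'(\xi_V)}+O\bigl(L^2(A_j2^{-n_j})^\alpha+A_j^2\bigr).
\]
The error is $O(L^2n_j^8A_j^{1+\alpha})=o(A_{j+1})$, by \eqref{eq:scales} and $\eps<\alpha$. Say that $V$ \emph{survives} if the sum of the first two terms is within $\sigma A_{j+1}/2$ of $T$. Survivors belong to $\mathcal V_{j+1}$.

Survival means that $(v^{(j)})'(\xi_V)/A_j$ lies in a given subinterval of $[-1/2,1/2]$ of length at least $\sigma A_{j+1}/A_j$. This quantity has the form $\omega+c'\omega'+c''\omega''$. Here $\omega$ is the variable of an active window containing $\xi_V$, the variables $\omega',\omega''$ belong to its two neighbors, and $|c'|,|c''|\le C$. With probability at least $c$ we have $|c'\omega'+c''\omega''|\le1/2$. Hence $V$ survives with probability at least $cA_{j+1}/A_j$.

\emph{Many candidates.} Group the words of $\mathcal V_j$ by the window containing $\xi_V$. Each group has $\nu$-mass at most $C\rho_j^s$. Indeed, stop the concatenation at the first prefix $V'$ with $\lambda_{g_1}[V']\ge|\log\rho_j|$. Each such prefix has mass at most $\rho_j^s$ by \eqref{eq:nu}. Since $\lambda_{g_j}[V']=\lambda_{g_1}[V']+o(1)$, the $g_j$-cylinders $I_{u01V'}$ have length at least $c\rho_j$. They have disjoint interiors, so boundedly many of them meet a given window.

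Split the windows into three classes according to their position modulo $3$. Within one class, the surviving masses of the groups are independent. If $c_1$ is small, some class has expected surviving mass at least $2c_1^{j+1}A_{j+1}$. By Chernoff's bound, a sum of independent variables in $[0,b]$ with mean $E$ is below $E/2$ with probability at most $e^{-E/(8b)}$. By \eqref{eq:scales} and $l=O(\log L)$, the ratio here satisfies
\[
 E/b\ge c\,c_1^{j+1}A_{j+1}\rho_j^{-s}\ge L^{-C}\rho_j^{-(s-(1+\eps)\beta_1)}\ge e^{cL^{1/3}}.
\]
This proves \eqref{eq:survive}.

Thus $\mathcal V_l\ne\varnothing$ outside an event of probability at most $le^{-L^3}$. Take the union of these events over the at most $d^{L^2+1}$ words $Y$ and over an $e^{-\beta_1L}$-net of values of $t$.
\end{proof}

\subsection{Moving the interval to an arbitrary target}

By the Borel--Cantelli lemma, for almost every $v$ with $g=g_*+v\in\E(R)$, the conclusion of Lemma~\ref{lem:fill} holds for both words $u$ and all large $L$. Fix such a map $g$. Constants may now depend on it.

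First apply the lemma with $u=01^{m+1}0$, $L=\lceil k/\beta_1\rceil$ and $Y=0^{L^2}$, once with $t=0$ and once with $t=2^{-k}$. By Lemma~\ref{lem:glue}, for every $k\ge k_0$ we obtain two words $W_k,W_k'$ of the form $u01V$, with at most $Ck$ letters, such that
\[
 \delta_k:=\lambda\langle W_k'\rangle-\lambda\langle W_k\rangle=2^{-k}+O(e^{-k}).
\]
Take $k_0$ so large that $0<\delta_k\le3\delta_{k+1}$ for $k\ge k_0$. Fix an integer $q\ge\max\{3,\lambda[0]/\delta_{k_0}\}$.

Now let $T$ be large, and put $L=\lfloor T-T^{9/10}\rfloor$ and $k_1=\lceil2L^{1/3}\rceil$. By the greedy algorithm, every number in $[0,\lambda[0]]$ is within $\delta_{k_1}=o(e^{-L^{1/3}})$ of a sum $\sum_{k=k_0}^{k_1}e_k\delta_k$ with integers $0\le e_k\le q$.

Given such digits, concatenate $e_k$ copies of $W_k'0^N$ and $q-e_k$ copies of $W_k0^N$ for all $k_0\le k\le k_1$. Append $i\ge0$ further zeros, and call the result $Y$. By Lemma~\ref{lem:glue},
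\[
 \lambda\langle Y\rangle=T_1+i\lambda[0]+\sum_ke_k\delta_k+o\bigl(e^{-L^{1/3}}\bigr),
\]
where $T_1=O(L^{5/6})$ depends neither on $i$ nor on the digits. Every maximal run of ones in $Y$ has either $m+1$ or fewer than $m$ letters, so $0Y0$ does not contain $01^m0$.

Let $T_*$ be given by Lemma~\ref{lem:fill} for $u=01^m0$ and this $L$. Then $T-T_*-T_1=(1+o(1))T^{9/10}$. So we can choose $i$ and the digits with $|Y|\le L$ and
\[
 |T-T_*-\lambda\langle Y\rangle|\le e^{-L^{1/3}}.
\]
The lemma provides a word $w=u01V0^NY0^N$ with $|\lambda[w]-T|\le2e^{-\beta_1L}\le e^{-\beta T}$. Its periodic repetition does not contain $1^{m+2}$.

Taking the union over integers $R$, we see that for every $g_*$ and almost every $v$, the map $g_*+v$ either is not in $\E_d^r$ or has the property in Proposition~\ref{prop:dense}. For fixed $m$, $R$ and a fixed lower bound on $T$, that property is a closed condition on $g\in\E(R)$. So the exceptional set is Borel, and the proposition follows.\qed

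\end{document}
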